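# The Möbius energy has infinitely many critical unknots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real-analytic unknots of arbitrarily large energy that are critical points of O'Hara's Möbius energy. Hence the gradient flow proposed by Freedman, He and Wang does not take every unknot to a round circle. We also show that the homology of the sublevel sets changes at these critical values. Consequently, no continuous deformation of the space of unknots can untangle all of them without increasing the energy. The examples are minimizers under a free cyclic symmetry of $S^3$. Within their symmetry class they are trapped behind an energy barrier, and the ratio of its height to their energy is unbounded.

## 1. Introduction

The Möbius energy of a closed embedded Lipschitz curve $\gamma$ in $\mathbb R^d$ is

$$
E(\gamma)=\iint\left(\frac1{|\gamma(u)-\gamma(v)|^2}-\frac1{d_\gamma(u,v)^2}\right)|\gamma'(u)|\,|\gamma'(v)|\,du\,dv,
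$$

where $d_\gamma$ is the distance along the curve. It was introduced by O'Hara [O]. Freedman, He and Wang [FHW] proved that it is Möbius invariant, that round circles are its absolute minimizers, and that it has a minimizer in every prime knot type. They also proposed studying its gradient flow.

Hatcher's proof of the Smale conjecture [Ha] implies that the space of unknots deformation retracts onto the round circles. A central question, going back to [FHW], is whether the energy realizes such a retraction:

> Is the round circle the only unknotted critical point of $E$? Does some gradient flow of $E$ take every unknot to a round circle?

See the introduction of [RS] for a recent statement.

The previous evidence was positive.

- Numerical flows untangle complicated unknots [KS].
- He [He] showed that closed planar critical curves are circles.
- Blatt proved that the $L^2$ gradient flow converges near local minimizers [B2], and that it takes every embedded planar curve to a circle [B3].

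The known non-round critical curves in $\mathbb R^3$ are knotted. They include the minimizers of [FHW], the torus knots of Kim and Kusner [KK], and the symmetric prime knots of Blatt, Gilsbach, Reiter and von der Mosel [BGRM].

We answer both questions in the negative. We work in $S^3\subset\mathbb C^2$ with chordal distances. Stereographic projection to $\mathbb R^3$ preserves $E$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $q\ge C$ be odd, and let $n\equiv2\pmod q$ be a prime, sufficiently large in terms of $q$. Then there is a real-analytic unknot $\gamma_{q,n}$ in $S^3$, invariant under*

$$
(z_1,z_2)\longmapsto(e^{2\pi i/n}z_1,\ e^{2\pi iq/n}z_2),
$$

*such that:*

1. *Its stereographic image is a critical point of $E$ with respect to all variations in $\mathbb R^3$.*
2. *Its energy $m=E(\gamma_{q,n})$ satisfies*
$$
\frac{n^2\log n}{5q}\le m\le C\,\frac{n^2\log n}{q}.
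$$
3. *Every smooth isotopy through invariant knots from $\gamma_{q,n}$ to a round circle contains a knot of energy at least*
$$
M:=\frac{\log q}{2}\cdot\frac{n^2\log n}{q}>m.
$$

By Dirichlet's theorem there are infinitely many such primes $n$. Thus $E$ has infinitely many critical values on the unknots. Each example is a non-round stationary solution of the flow studied in [He, B2, B3].

One might hope to avoid these critical points by modifying the flow. The next two results exclude this. Let $\mathcal U$ be the space of smooth unknotted embeddings of $\mathbb R/\mathbb Z$, either in $S^3$ or in $\mathbb R^3$, with the $C^\infty$ topology. Put $\mathcal U^c=\{\gamma\in\mathcal U:E(\gamma)<c\}$.

**Theorem 2.** *With the notation of Theorem 1,*

$$
H_*(\mathcal U^b,\mathcal U^a;\mathbb F_n)\ne0\qquad\text{whenever } a<m<b<M.
$$

**Corollary 3.** *Let $\Psi:[0,\infty)\times\mathcal U\to\mathcal U$ be continuous, with $\Psi_0=\mathrm{id}$. Suppose that $t\mapsto E(\Psi_t\gamma)$ is nonincreasing for every $\gamma$. Then*

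$$
\sup_{\gamma\in\mathcal U}\ \lim_{t\to\infty}E(\Psi_t\gamma)=\infty .
$$

The map $\Psi$ need not be a flow, and it need not respect any symmetry.

We do not claim that the examples are local minimizers once the symmetry is dropped. Whether there is a non-round *stable* unknot remains open.

**Outline.** We minimize among symmetric unknots that have linking number $1-n$ with the circle $\{z_2=0\}$. A symmetric curve touching this circle has energy at least $M$ (Section 3). There is a symmetric unknot with this linking number whose energy is smaller by a factor of order $\log q$ (Section 4). A minimizing sequence therefore cannot reach the circle, and its limit is critical (Section 5). The last step uses Palais's principle of symmetric criticality [P2], as do [KK, BGRM]. Theorem 2 follows by a localization argument in equivariant cohomology (Section 6).

## 2. Preliminaries

Let $\mathfrak B=H^{3/2}\cap W^{1,\infty}(\mathbb R/\mathbb Z,\mathbb R^d)$. We use the following published results.

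- **(F1)** For each $e$ there is a $K$ such that $E(\gamma)\le e$ implies $d_\gamma(u,v)\le K|\gamma(u)-\gamma(v)|$ for all $u,v$. See [O], [FHW], or [B3, §2] for general $d$.
- **(F2)** A closed curve of finite energy in $\mathbb R^3$ is a tame knot [FHW, Theorem 4.1].
- **(F3)** A constant-speed curve of finite energy belongs to $\mathfrak B$ [B1]. The injective curves with $\operatorname{ess\,inf}|\gamma'|>0$ form an open subset of $\mathfrak B$, on which $E$ is continuously differentiable [BRS].
- **(F4)** If a constant-speed curve of finite energy has vanishing first variation in every smooth direction, then it is smooth [BRS] and real analytic [BV].

Composition with a smooth map is a differentiable operation on $\mathfrak B$. This follows from the chain rule, because Lipschitz functions are multipliers on $H^{1/2}\cap L^\infty$.

The next two lemmas are variants of results in [FHW]. We include proofs in the form we need.

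**Lemma 2.1.** *Let $\gamma$ be a closed embedded rectifiable curve in $S^3$, and let $\Pi$ be stereographic projection from a point off $\gamma$. Then $E(\Pi\gamma)=E(\gamma)$.*

*Proof.* Parametrize $\gamma$ by arclength. The function $\varphi=|D\Pi|\circ\gamma$ is positive and Lipschitz, and

$$
|\Pi\gamma(s)-\Pi\gamma(t)|^2=\varphi(s)\varphi(t)\,|\gamma(s)-\gamma(t)|^2 .
$$

Restrict both energy integrals to $d_\gamma(s,t)\ge\varepsilon$. The chordal terms agree. Integrating the intrinsic terms in $t$ shows that they differ by

$$
\int\left(\frac{\varphi(s)+\varphi(s+\varepsilon)}{\int_s^{s+\varepsilon}\varphi}-\frac2\varepsilon\right)ds .
$$

This integrand is bounded uniformly in $\varepsilon$, and it tends to zero wherever $\varphi$ is differentiable. Let $\varepsilon\to0$. ∎

**Lemma 2.2.** *Let $\gamma_j:\mathbb R/\mathbb Z\to S^3$ be constant-speed unknots with bounded energies and with lengths $L_j$ bounded away from zero. Then a subsequence converges uniformly to a constant-speed unknot $\gamma$, and $E(\gamma)\le\liminf E(\gamma_j)$ along this subsequence.*

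*Proof.* By (F1), $L_j\le4K$. After passing to a subsequence, $L_j\to L>0$, and $\gamma_j$ converges uniformly to a bi-Lipschitz embedding $\gamma$ with $|\gamma'|\le L$. Fatou's lemma gives

$$
\iint\left(\frac{L^2}{|\gamma(u)-\gamma(v)|^2}-\frac1{|u-v|^2}\right)dv\,du\le\liminf E(\gamma_j).
$$

The inner integral diverges wherever $|\gamma'(u)|<L$. Hence $|\gamma'|=L$ almost everywhere, and the left side equals $E(\gamma)$.

By (F2) and Lemma 2.1, $\gamma$ has a closed topological tubular neighbourhood $N$. For large $j$, the curve $\gamma_j$ lies in the interior of $N$ and is homotopic there to $\gamma$. The map $\pi_1(\partial N)\to\pi_1(N\setminus\gamma_j)$ is injective. Indeed, an element of its kernel is null-homologous in $N$, so it is a multiple of the meridian. Its linking number with $\gamma_j$ then shows that this multiple is zero.

If $\gamma$ were knotted, $\pi_1(\partial N)$ would also inject into the fundamental group of the exterior of $N$, by the loop theorem. Van Kampen's theorem would then embed $\mathbb Z^2$ in $\pi_1(S^3\setminus\gamma_j)=\mathbb Z$, which is impossible. ∎

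## 3. The symmetry and the barrier

Let $q\ge3$ be odd, and let $n>q$ be a prime with $n\equiv2\pmod q$. Throughout, $n$ is sufficiently large in terms of $q$. **The constants implicit in $\lesssim$ and $\gtrsim$ are independent of both $q$ and $n$.**

For $\lambda^n=1$, put $g_\lambda(z_1,z_2)=(\lambda z_1,\lambda^qz_2)$. These maps form a cyclic group $G$ of order $n$, acting freely on $S^3$. Set

$$
\zeta=e^{2\pi i/n},\qquad \omega=\exp\left(2\pi i\Big(\frac{q-1}{2q}+\frac1{nq}\Big)\right).
$$

Since $q$ divides $n(q-1)/2+1$, and the argument of $\omega$ lies in $[2\pi/3,\pi]$, we have

$$
\omega^n=1,\qquad\omega^q=\zeta,\qquad|1-\omega|\ge1. \tag{1}
$$

Thus $h=g_\omega$ generates $G$, and $h(z_1,z_2)=(\omega z_1,\zeta z_2)$.

Define $(S\gamma)(u)=h^{-1}\gamma(u+1/n)$. We call a curve $\gamma:\mathbb R/\mathbb Z\to S^3$ *symmetric* if $S\gamma=\gamma$.

The *axis* is the circle $\Gamma=\{z_2=0\}\subset S^3$. If $\gamma$ misses $\Gamma$, let $\deg\gamma$ be the winding number of $z_2\circ\gamma$ about $0$.

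**Proposition 3.1.** *Let $\gamma$ be a symmetric embedded curve of constant speed.*

(a) *If $\gamma$ meets $\Gamma$, then $E(\gamma)\ge M$.*

(b) *If $\gamma$ misses $\Gamma$ and $\deg\gamma=1-n$, then $E(\gamma)\ge n^2\log n/(5q)$.*

*Proof.* Parametrize by arclength and write the length as $n\ell$, so that $\gamma(s+\ell)=h\gamma(s)$. Fix $x=\gamma(s)$ and put $r_k=|h^kx-x|$ for $1\le k\le n-1$. The triangle inequality gives $|\gamma(s+k\ell+t)-x|\le r_k+|t|$. Hence

$$
\int_{-\ell/2}^{\ell/2}\frac{dt}{|\gamma(s+k\ell+t)-x|^2}\ \ge\ \frac2{r_k}-\frac2{r_k+\ell/2}\ \ge\ \frac2{r_k}-\frac4\ell .
$$

The energy integrand is nonnegative, so we may discard the points within intrinsic distance $\ell/2$ of $x$. On the remaining points, the integral of $d_\gamma^{-2}$ is at most $4/\ell$. Summing over $k$ and integrating over $s$ gives

$$
E(\gamma)\ge2\int_0^{n\ell}\sum_{\lambda\ne1}\frac{ds}{|g_\lambda\gamma(s)-\gamma(s)|}-4n^2 .
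$$

For $x=(z_1,z_2)\in S^3$ we have $|g_\lambda x-x|\le|1-\lambda|(1+q|z_2|)$. Moreover,

$$
\sum_{\lambda\ne1}\frac1{|1-\lambda|}\ge\frac n\pi\sum_{k=1}^{(n-1)/2}\frac1k\ge\frac n\pi\log\frac n2 .
$$

Since $|z_2(\gamma(s))|$ has period $\ell$, we obtain

$$
E(\gamma)\ge\frac{2n^2}{\pi}\Big(\log\frac n2\Big)\,I-4n^2,\qquad I=\int_{-\ell/2}^{\ell/2}\frac{ds}{1+q|z_2(\gamma(s))|}. \tag{2}
$$

(a) Shift the parameter so that $\gamma(0)\in\Gamma$. Then $|z_2(\gamma(s))|\le|s|$. By (1), $\ell\ge|h\gamma(0)-\gamma(0)|=|1-\omega|\ge1$. Therefore

$$
I\ge\frac2q\log\Big(1+\frac q2\Big)\ge\frac{\log q}{q}.
$$

Since $2/\pi>1/2$, inequality (2) proves (a) for large $n$.

(b) If $|z_1|\ge1/2$ at some point of $\gamma$, then (1) gives $\ell\ge1/2$. Otherwise $|z_2|>1/2$ everywhere on $\gamma$, and the degree gives $n\ell\ge\pi(n-1)$. In both cases $\ell\ge1/2$, so $I\ge1/(2+2q)\ge3/(8q)$. Since $3/(4\pi)>1/5$, inequality (2) proves (b). ∎

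## 4. An unknot below the barrier

**Proposition 4.1.** *There is a smooth symmetric unknot $\gamma_0$, disjoint from $\Gamma$, with*

$$
\deg\gamma_0=1-n,\qquad E(\gamma_0)\lesssim n^2\Big(\frac{\log n}{q}+\sqrt q\Big).
$$

*Proof.* Put $T=2\pi(1-1/n)$. We use the parameter circle $\mathbb R/nT\mathbb Z$, which has length $2\pi(n-1)$. Define

$$
w(kT+u)=\omega^k\,\frac{\min(u,T-u)}{2\pi}\quad(0\le u\le T),\qquad p(u)=\big(w(u),e^{-iu}\big)\in\mathbb C^2 .
$$

Then $|w|\le1/2$. Since $e^{-iT}=\zeta$, we have $p(u+T)=hp(u)$. The map

$$
\Lambda(z,e)=\big(z,\sqrt{1-|z|^2}\,e\big)
$$

is a smooth bi-Lipschitz embedding of $\{|z|\le1/2\}\times S^1$ into $S^3\setminus\Gamma$, and it commutes with $G$. The curve $\gamma_0$ will be a smoothing of $\Lambda\circ p$.

**Step 1: $\Lambda\circ p$ is an unknot.** This curve is an arc presentation in the sense of [Cr]. Consider the discs

$$
P_k=\{(z_1,z_2)\in S^3:z_1\in\omega^k[0,1]\},\qquad0\le k<n.
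$$

They have disjoint interiors and the common boundary circle $\{z_1=0\}$.

The arc $\Lambda p([kT,(k+1)T])$ lies in $P_k$. It is simple because $T<2\pi$. It meets $\partial P_k$ only at its endpoints $(0,\zeta^k)$ and $(0,\zeta^{k+1})$.

Let $J_k$ be the short boundary arc between these endpoints. The two arcs bound a piecewise smooth disc $\Delta_k\subset P_k$ with $\Delta_k\cap\partial P_k=J_k$. Distinct discs $\Delta_k$ meet at most in endpoints of the $J_k$. We can therefore slide the arcs across their discs, one at a time. This isotopes $\Lambda\circ p$ to the great circle $\bigcup_kJ_k$.

**Step 2: distant parameters.** Call a pair $(u,v)$ *far* if its distance on the parameter circle is at least $1$. We claim that

$$
|p(u)-p(v)|\gtrsim n^{-2}\quad\text{for far pairs}, \tag{3}
$$

and that

$$
\iint_{\rm far}\frac{du\,dv}{|p(u)-p(v)|^2}\lesssim n^2\Big(\frac{\log n}q+\sqrt q\Big). \tag{4}
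$$

The curve $p$ consists of the $2n$ arcs $g_\lambda\alpha$ and $g_\lambda\beta$, where

$$
\alpha(x)=p(x)=\Big(\frac x{2\pi},e^{-ix}\Big),\qquad\beta(y)=p(-y)=\Big(\frac{\omega^{-1}y}{2\pi},e^{iy}\Big),\qquad0\le x,y\le\frac T2 .
$$

By symmetry, it suffices to treat the pairs $(\alpha,g_\lambda\alpha)$, $(\beta,g_\lambda\beta)$ and $(\alpha,g_\lambda\beta)$, sum over $\lambda$, and multiply by $2n$.

For $x,y\ge0$ and $|\mu|=1$ we have

$$
|x-\mu y|\ge\max\Big(|x-y|,\ \tfrac12(x+y)|1-\mu|\Big). \tag{5}
$$

This follows from the identity $|x-e^{i\theta}y|^2=(x-y)^2\cos^2\frac\theta2+(x+y)^2\sin^2\frac\theta2$.

*Arcs of the same kind.* Let $D$ be either $|\alpha(x)-g_\lambda\alpha(y)|$ or $|\beta(x)-g_\lambda\beta(y)|$. Apply (5) to the first coordinate. The second coordinates differ by at least $|1-\lambda^q|-|x-y|$. Hence

$$
D\gtrsim|x-y|+x|1-\lambda|+|1-\lambda^q| .
$$

For $\lambda=1$, far pairs have $D\gtrsim1$ and contribute $O(1)$. For $\lambda\ne1$ we have $D\gtrsim1/n$, and integration in $y$ gives

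$$
\iint\frac{dx\,dy}{D^2}\lesssim Q_\lambda:=\int_0^\pi\frac{dx}{x|1-\lambda|+|1-\lambda^q|}.
$$

Write $\lambda=\zeta^k$ with $0<|k|<n/2$.

If $|k|\le n/(2q)$, then $|1-\lambda^q|\ge4q|k|/n$. These terms sum to $O\big((n/q)\log n\big)$.

If $|k|>n/(2q)$, then $|1-\lambda|\ge2/q$, and the arithmetic–geometric mean inequality gives $Q_\lambda\lesssim\sqrt q\,|1-\lambda^q|^{-1/2}$. The map $\lambda\mapsto\lambda^q$ permutes the nontrivial $n$th roots of unity, so these terms sum to $O(n\sqrt q)$.

*Arcs of different kinds.* Let $D=|\alpha(x)-g_\lambda\beta(y)|$ and $\sigma=x+y$. By (5),

$$
D\gtrsim|x-y|+\sigma|\lambda-\omega|+|1-\lambda^qe^{i\sigma}|. \tag{6}
$$

Define

$$
\delta_\lambda=|\lambda-\omega|\,|1-\lambda^q|\quad(\lambda\ne1,\omega),\qquad\delta_1=\delta_\omega=1/n .
$$

Then $n^{-2}\le\delta_\lambda\le4$. We check that $D\gtrsim\delta_\lambda$ for far pairs.

- If $\lambda\ne1,\omega$, this follows from (6), because $|1-\lambda^q|\le|1-\lambda^qe^{i\sigma}|+\sigma$ and $|\lambda-\omega|\le2$.
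- If $\lambda=1$, the parameter distance is $\sigma\ge1$. Then (1) and (6) give $D\gtrsim1$.
- If $\lambda=\omega$, then $g_\omega\beta(y)=p(T-y)$, so the parameter distance is $T-\sigma\ge1$. The number $\lambda^qe^{i\sigma}$ has argument $\sigma+2\pi/n\in[2\pi/n,\,2\pi-1]$. Then (6) gives $D\gtrsim1/n$.

This completes the proof of (3). Integrating in the variables $x-y$ and $\sigma$, we also obtain

$$
\iint_{\rm far}\frac{dx\,dy}{D^2}\lesssim\int_0^{2\pi}\frac{d\sigma}{|1-\lambda^qe^{i\sigma}|+\delta_\lambda}\lesssim\log\frac8{\delta_\lambda}.
$$

Since $\prod_{\lambda\ne1}|1-\lambda|=n$, we have

$$
\prod_{\lambda\ne1,\omega}\delta_\lambda=\frac{n^2}{|1-\omega|\,|1-\zeta|}\ge1 .
$$

Thus $\sum_\lambda\log(8/\delta_\lambda)\lesssim n$. Adding the contributions proves (4).

**Step 3: smoothing.** Let $\eta=n^{-3}$. Let $\tilde w$ be the convolution of $w$ with a standard mollifier supported in $[-\eta,\eta]$, and put

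$$
\gamma_0(u)=\Lambda\big(\tilde w(u),e^{-iu}\big).
$$

This curve is smooth, misses $\Gamma$, has degree $1-n$, and satisfies $\gamma_0(u+T)=h\gamma_0(u)$. Its speed is bounded above and below by absolute constants.

We have $|\tilde w-w|\le\eta$. By (3), replacing $w$ by $(1-t)w+t\tilde w$, for $0\le t\le1$, changes the distances of far pairs by at most a factor of $2$. Distinct parameters with the same value of $e^{-iu}$ form a far pair. The interpolation is therefore an isotopy of closed braids, and $\gamma_0$ is an unknot. For the same reason, (4) bounds the contribution of far pairs to $E(\gamma_0)$, up to an absolute constant.

It remains to treat the pairs with $t=|u-v|<1$. For these, the second coordinate gives $|\gamma_0(u)-\gamma_0(v)|\gtrsim t$. If an arc has length $l$, chord $r$ and unit tangent $\tau$, then

$$
l^2-r^2=\tfrac12\iint|\tau(s)-\tau(s')|^2\,ds\,ds' .
$$

Hence the energy integrand is $\lesssim t^{-2}(\operatorname{osc}_{[u,v]}\tau)^2$.

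We have $|\tau'|\lesssim1/\eta$ everywhere. At distance more than $\eta$ from the $2n$ corners of $w$, we have $|\tau'|\lesssim1$. The integrand is thus always $\lesssim\min(t^{-2},\eta^{-2})$, and it is $\lesssim1$ unless $[u,v]$ comes within $\eta$ of a corner. For fixed $t$, the exceptional $u$ have measure $\lesssim n(t+\eta)$. These pairs therefore contribute at most a constant times

$$
n+n\int_0^1(t+\eta)\min(t^{-2},\eta^{-2})\,dt\lesssim n\log n .
$$

This proves the energy bound. Finally, reparametrize $\gamma_0$ with constant speed on $\mathbb R/\mathbb Z$. The result is symmetric. ∎

## 5. Proof of Theorem 1

Let $\mathcal A$ be the set of symmetric constant-speed unknots of finite energy that miss $\Gamma$ and have degree $1-n$. Put $m=\inf_{\mathcal A}E$.

For $n$ large, in particular with $\log n\ge q^{3/2}$, Propositions 3.1(b) and 4.1 give

$$
\frac{n^2\log n}{5q}\le m\le C_0\,\frac{n^2\log n}q
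$$

with an absolute constant $C_0$. From now on assume $\log q>2C_0$, so that $m<M$.

**The infimum is attained.** The lengths of curves in $\mathcal A$ are bounded below, because

$$
|hx-x|\ge|1-\zeta|\qquad\text{for all }x\in S^3. \tag{7}
$$

By Lemma 2.2, a minimizing sequence has a subsequence converging uniformly to a symmetric constant-speed unknot $\gamma$ with $E(\gamma)\le m<M$. By Proposition 3.1(a), $\gamma$ misses $\Gamma$. Uniform convergence then gives $\deg\gamma=1-n$. Thus $\gamma\in\mathcal A$ and $E(\gamma)=m$.

**The minimizer is critical.** Let $\Pi$ be stereographic projection from a point off $\gamma$. By (F3), $\gamma\in\mathfrak B$ and $E$ is differentiable at $\gamma$. For an $\mathbb R^4$-valued $\xi\in\mathfrak B$ with $\langle\xi,\gamma\rangle=0$, put

$$
\gamma_t=\frac{\gamma+t\xi}{|\gamma+t\xi|}.
$$

This is a differentiable path in $\mathfrak B$ with initial velocity $\xi$.

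For small $t$, the curve $\gamma_t$ is an unknot. Indeed, $\Pi\gamma$ is bi-Lipschitz, so the map

$$
\Pi\gamma(u)\longmapsto\Pi\gamma_t(u)-\Pi\gamma(u)
$$

has Lipschitz constant $O(|t|)$. By Kirszbraun's theorem it extends to a map $H_t:\mathbb R^3\to\mathbb R^3$ with the same constant. When this constant is less than $1$, the map $\mathrm{id}+H_t$ is a homeomorphism of $\mathbb R^3$ taking $\Pi\gamma$ to $\Pi\gamma_t$.

Suppose first that $S\xi=\xi$. For small $t$ of either sign, the constant-speed reparametrization of $\gamma_t$ then belongs to $\mathcal A$. Hence $dE(\gamma)\xi=0$.

For a general tangent field $\xi$, the identities $E\circ S=E$ and $S\gamma=\gamma$ give

$$
dE(\gamma)\,\xi=dE(\gamma)\Big(\frac1n\sum_{k=0}^{n-1}S^k\xi\Big)=0 .
$$

Now let $f\in\mathfrak B$ be $\mathbb R^3$-valued. By Lemma 2.1,

$$
\frac d{dt}\Big|_{t=0}E(\Pi\gamma+tf)=\frac d{dt}\Big|_{t=0}E\big(\Pi^{-1}(\Pi\gamma+tf)\big)=0 .
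$$

Write $\Pi\gamma=c\circ\psi$, where $c$ has constant speed. The diffeomorphism $\psi$ is $C^{1,1}$, so $f\circ\psi\in\mathfrak B$ for every smooth $f$. The first variation of $c$ therefore vanishes in every smooth direction. By (F4), $c$ is real analytic, and hence so is $\gamma$. Setting $\gamma_{q,n}=\gamma$ proves statements 1 and 2.

**The barrier.** Consider a smooth isotopy of $G$-invariant knots starting at $\gamma$, and parametrize them with constant speed. Since $h$ is an isometry of odd order $n$, it acts on each knot as a parameter shift by a multiple of $1/n$. By continuity, this shift is always $1/n$. Thus every knot in the isotopy is symmetric.

If the energy stays below $M$, no knot in the isotopy meets $\Gamma$, so the degree remains $1-n$. A round circle missing $\Gamma$ has degree $0$ or $\pm1$, because its $z_2$-coordinate traces a possibly degenerate ellipse once. This proves statement 3. ∎

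## 6. The topology of the sublevel sets

Let $\mathcal V$ be the space of smooth constant-speed unknots in $S^3$. The operator $S$ generates an action of $G\cong\mathbb Z/n$ on $\mathcal V$. This action preserves $E$ and fixes $\gamma_{q,n}$. All homology and cohomology below has coefficients in $\mathbb F_n$.

The following argument is a version of Smith–Borel localization; see [tD, Chapter III]. Since $\mathcal V$ is infinite-dimensional, we construct the required class directly.

**Proposition 6.1.** *Let $Y\subset X\subset\mathcal V$ be $G$-invariant subspaces such that*

$$
\gamma_{q,n}\in X,\qquad\sup_XE<M,\qquad\sup_YE<m .
$$

*Then $H_*(X,Y)\ne0$.*

*Proof.* For $N\ge1$, let $R_N$ be the finite-dimensional space of $\mathbb C^2$-valued functions on the grid $\frac1{nN}\mathbb Z/\mathbb Z$. The formula for $S$ makes $R_N$ a unitary representation of $G$. The subrepresentation $W=(1-S)R_N$ has no nonzero fixed vector. Define a continuous equivariant map and its zero set by

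$$
f_N:X\to W,\qquad f_N(\gamma)=(\gamma-S\gamma)|_{\rm grid},\qquad Z_N=f_N^{-1}(0).
$$

We claim that, for large $N$, every curve in $Z_N$ misses $\Gamma$, and no curve in $Z_N\cap Y$ has degree $1-n$.

Otherwise, take counterexamples $\gamma_N\in Z_N$ along a sequence $N\to\infty$. Their lengths are bounded below by (7). By Lemma 2.2, a subsequence converges uniformly to a constant-speed unknot $\gamma$ with $E(\gamma)<M$. The grids become dense, so $\gamma$ is symmetric. By Proposition 3.1(a), it misses $\Gamma$. Hence the $\gamma_N$ eventually miss $\Gamma$ and have the same degree as $\gamma$. Being counterexamples, they must then lie in $Y$ and have degree $1-n$. This gives $\gamma\in\mathcal A$ and $E(\gamma)<m$, a contradiction.

Fix such an $N$, and let $Z\subset Z_N$ consist of the curves of degree $1-n$. The set $Z$ is invariant, and it is open and closed in $Z_N$. It contains $\gamma_{q,n}$ and is disjoint from $Y$. The set $O=X\setminus(Z_N\setminus Z)$ is an invariant open neighbourhood of $Z$, and $f_N$ restricts to a map of pairs

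$$
(O,O\setminus Z)\longrightarrow(W,W\setminus0).
$$

Let $H_G^*$ denote Borel cohomology, and put $r=\dim_{\mathbb C}W$. Pull back the equivariant Thom class of $W$, and take its image under excision and restriction:

$$
H_G^{2r}(O,O\setminus Z)\cong H_G^{2r}(X,X\setminus Z)\longrightarrow H_G^{2r}(X,Y).
$$

The restriction of the resulting class to the fixed point $\gamma_{q,n}$ is the Euler class of $W$ in $H^{2r}(BG)$.

Since $W$ is a sum of nontrivial characters, this Euler class equals $k_1\cdots k_r\,x^r$, where each $k_i\in\mathbb F_n$ is nonzero and $x\in H^2(BG)$ generates a polynomial subalgebra. It is nonzero because $n$ is prime. Hence $H_G^*(X,Y)\ne0$.

The Serre spectral sequence

$$
H^i\big(BG;H^j(X,Y)\big)\Longrightarrow H_G^{i+j}(X,Y)
$$

now shows that $H^*(X,Y)\ne0$. Over a field, this is equivalent to the assertion. ∎

**Proof of Theorem 2.** First consider unknots in $S^3$. Linear interpolation between a parameter and normalized arclength deformation retracts $\mathcal U$ onto $\mathcal V$ without changing $E$. Apply Proposition 6.1 with $X=\mathcal V\cap\mathcal U^b$ and $Y=\mathcal V\cap\mathcal U^a$.

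To pass to $\mathbb R^3$, consider

$$
\mathcal P=\{(\gamma,x):\gamma\in\mathcal U(S^3),\ x\in S^3\setminus\gamma\},
$$

with sublevel sets $\mathcal P^c$ defined by $E(\gamma)<c$. By isotopy extension [P1], the projection $\mathcal P\to\mathcal U(S^3)$ is a fibre bundle. Its fibre is homotopy equivalent to a circle, and linking number with $\gamma$ trivializes the first homology of the fibres. In the Serre spectral sequence, the lowest nonzero group $H_k(\mathcal U^b,\mathcal U^a)$ therefore survives. Hence $H_*(\mathcal P^b,\mathcal P^a)\ne0$.

Regard $S^3$ as the unit quaternions, and let $\Pi$ be stereographic projection from $1$. The map

$$
(\gamma,x)\longmapsto\big(\Pi(x^{-1}\gamma),\,x\big)
$$

is a homeomorphism $\mathcal P\to\mathcal U(\mathbb R^3)\times S^3$ that preserves the energy. The Künneth formula gives the result in $\mathbb R^3$. ∎

**Proof of Corollary 3.** Suppose that all the limits are less than some number $a$. Choose $q$ and $n$ with $m>a$, and choose $b\in(m,M)$.

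The sets $\{\gamma:E(\Psi_t\gamma)<a\}$ are open, increase with $t$, and cover $\mathcal U$. Every relative singular cycle of $(\mathcal U^b,\mathcal U^a)$ has compact support, so some $\Psi_t$ maps it into $\mathcal U^a$. The maps $\Psi_s$, for $0\le s\le t$, form a homotopy of maps of this pair. Hence $H_*(\mathcal U^b,\mathcal U^a)=0$, contradicting Theorem 2. ∎

**Remark (comparable energies).** On $S^3$, Corollary 3 also holds with $E$ replaced by any continuous functional $F$ that is invariant under rotations and reparametrizations and satisfies $A^{-1}E\le F\le AE$ for some constant $A\ge1$. To see this, choose $q$ so large that $M>2A^2m$. Apply Proposition 6.1 to $X=\{F<2Am\}$ and $Y=\{F<m/(2A)\}$, and repeat the last proof with $n$ large. The obstruction therefore survives every such modification of the energy.

## References

[B1] S. Blatt, *Boundedness and regularizing effects of O'Hara's knot energies*, J. Knot Theory Ramifications 21 (2012).

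[B2] S. Blatt, *The gradient flow of the Möbius energy near local minimizers*, Calc. Var. Partial Differential Equations 43 (2012), 403–439.

[B3] S. Blatt, *The gradient flow of the Möbius energy: ε-regularity and consequences*, Anal. PDE 13 (2020), no. 3; arXiv:1601.07023.

[BGRM] S. Blatt, A. Gilsbach, P. Reiter, H. von der Mosel, *Stability of knot equivalence at low regularity, and symmetric critical knots for the Möbius energy*, arXiv:2512.02998.

[BRS] S. Blatt, P. Reiter, A. Schikorra, *Harmonic analysis meets critical knots. Critical points of the Möbius energy are smooth*, Trans. Amer. Math. Soc. 368 (2016); arXiv:1202.5426.

[BV] S. Blatt, N. Vorderobermeier, *On the analyticity of critical points of the Möbius energy*, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1805.05739.

[Cr] P. Cromwell, *Embedding knots and links in an open book I: Basic properties*, Topology Appl. 64 (1995), 37–58.

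[tD] T. tom Dieck, *Transformation Groups*, de Gruyter, 1987.

[FHW] M. Freedman, Z.-X. He, Z. Wang, *Möbius energy of knots and unknots*, Ann. of Math. 139 (1994), 1–50.

[Ha] A. Hatcher, *A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$*, Ann. of Math. 117 (1983), 553–607.

[He] Z.-X. He, *The Euler–Lagrange equation and heat flow for the Möbius energy*, Comm. Pure Appl. Math. 53 (2000), 399–431.

[KK] D. Kim, R. Kusner, *Torus knots extremizing the Möbius energy*, Experiment. Math. 2 (1993), 1–9.

[KS] R. Kusner, J. Sullivan, *Möbius energies for knots and links, surfaces and submanifolds*, in Geometric Topology (Athens, GA, 1993), AMS/International Press, 1997.

[O] J. O'Hara, *Energy of a knot*, Topology 30 (1991), 241–247.

[P1] R. Palais, *Local triviality of the restriction map for embeddings*, Comment. Math. Helv. 34 (1960), 305–312.

[P2] R. Palais, *The principle of symmetric criticality*, Comm. Math. Phys. 69 (1979), 19–30.

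[RS] P. Reiter, H. Schumacher, *Sobolev gradients for the Möbius energy*, Arch. Ration. Mech. Anal. 242 (2021); arXiv:2005.07448.
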